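\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\dist}{\mathrm{dist}}

\title{Revisiting the Smoothed Simplex Method:\\ Strict Complementarity and Arbitrary Pivot Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spielman and Teng proved that the simplex method with the shadow vertex rule takes polynomially many pivots on Gaussian perturbations of any linear program, and asked what happens for the rules in common use. We answer this question, up to the power of $d$ in the exponent, for runs that may start at any vertex. We first show that such runs need not be polynomial. There are programs with $d$ variables and at most $3d$ constraints on which, after a perturbation of inverse polynomial size, Dantzig's rule, the steepest edge rule and the greatest improvement rule all take $2^{\Omega(d^{1/3})}$ pivots from some vertex. We then prove that perturbation does rule out exponential behavior, for \emph{every} pivot rule. With $n$ constraints and noise level $\sigma$, the longest monotone path has expected length $n^{O(\sqrt d)}\sigma^{-2}$. When only the right-hand side and the objective are perturbed, we obtain upper and lower bounds that both have the exponent $\sqrt d$. The upper bounds rest on a relaxed strict complementarity condition, which replaces the ambient dimension by $\sqrt d$ at every level of the objective.
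\end{abstract}

\section{Introduction}
The simplex method (Algorithm \ref{alg:simplex} below) maximizes a linear function over a polyhedron by walking along improving edges, which are selected by a pivot rule. It is fast in practice, yet the classical rules take exponentially many pivots in the worst case. This was shown by Klee and Minty \cite{KM} for Dantzig's rule, by Jeroslow \cite{J} for the greatest improvement rule, and by Goldfarb and Sit \cite{GS} for the steepest edge rule. Subexponential worst-case bounds are known for specially designed randomized rules \cite{K,MSW}.

To explain the discrepancy, Spielman and Teng \cite{ST} added a little Gaussian noise to an arbitrary program and proved that a two-phase method based on the shadow vertex rule then runs in expected polynomial time. Their bound was improved in a long line of work, including \cite{V,DH,HLZ,BH}. Like the average-case analysis of Borgwardt \cite{B}, all of these results use the fact that a shadow vertex path is described by a two-dimensional projection. The paths of the classical rules have no such description. Spielman and Teng left the analysis of other rules open, and named the greatest improvement and steepest edge rules as candidates.

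Two obvious approaches fail. Counting vertices does not help, since a slightly perturbed cube still has $2^d$ of them. Bounds through global condition numbers, such as that of Kitahara and Mizuno \cite{KiM} for Dantzig's rule, depend on the smallest positive slack at a vertex, and Rademacher and Shu \cite{RS} showed that quantities of this kind can be exponentially small even for Gaussian polytopes. To the best of our knowledge, neither a subexponential upper bound nor a superpolynomial lower bound was known for any of the three classical rules under Gaussian perturbations. We therefore ask:
\begin{center}
\textit{How many pivots can the simplex method take on a perturbed program\\ when it does not follow the shadow vertex rule?}
\end{center}

We begin with a negative answer. For all three classical rules, the smoothed number of pivots from the worst starting vertex is at least $2^{\Omega(d^{1/3})}$. We then prove our main result: for every pivot rule and every starting vertex, it is at most $n^{O(\sqrt d)}\sigma^{-2}$. Thus, for $n$ and $1/\sigma$ polynomial in $d$, the worst-start smoothed complexity of the classical rules is neither polynomial nor exponential. Table \ref{table:compare} compares these bounds with earlier ones.

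Our argument resembles an idea that Garber \cite{G} developed for the Frank-Wolfe method. Under strict complementarity with margin $\delta$, a point with objective error $h$ is within $O(h/\delta)$ of the optimal face, so the rate of convergence is governed by the dimension of that face instead of the ambient dimension. The same margin makes the face stable under noise. We use a margin far from the optimum. A perturbed program has no useful margin that is valid at all vertices, but it has one if we allow $\sqrt d$ exceptions at each vertex. We show that any stretch of a path on which the objective barely increases stays close to an affine subspace of dimension $\sqrt d$, and that the margin allows only $n^{O(\sqrt d)}$ vertices near such a subspace. In the lower bound, a margin keeps exponentially many low-dimensional faces intact under the noise, and we find one on which the noise cancels.

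Several other ingredients have precedents. Bounding the progress of sequences of steps by a union bound is standard in the smoothed analysis of local search \cite{ER,ABPW}, and a square root in the exponent arises in \cite{MR} from a similar tradeoff. Our hard core is a product of polygons in the style of \cite{J,AZ}, arranged to be well conditioned. The cancellation of noise adapts the second moment method for number partitioning and Gaussian discrepancy \cite{KKLO,C,TMR}. Christ and Yannakakis \cite{CY} proved superpolynomial smoothed lower bounds for policy iteration, under perturbations that preserve the transition graph. Here every entry is perturbed, including the zeros.

We stress that the starting vertex in our lower bound is chosen after the noise, as is customary when smoothed upper bounds are proved for local search. The lower bound does not exclude a polynomial bound for the starting vertex produced by a particular first phase.

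\begin{table}[t]
\centering\footnotesize\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}\hline
ref. & pivot rule & perturbed data & start & \#pivots\\\hline
\cite{KM,J,GS} & classical & none & worst & $2^{\Omega(d)}$\\\hline
\cite{ST} & shadow vertex & $A,b$ & own first phase & $\mathrm{poly}(n,d,1/\sigma)$\\\hline
\cite{BH} & shadow vertex & $A,b$ & own first phase & $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$\\\hline
Thm.~\ref{thm:lower} & classical & $A,b$ or $A,b,c$ & worst & $2^{\Omega(d^{1/3})}$\\\hline
Thm.~\ref{thm:main} & every rule & $A,b$ or $A,b,c$ & every & $n^{O(\sqrt d)}\sigma^{-2}$\\\hline
Thm.~\ref{thm:bc} & classical & $b,c$ & worst & $2^{\Omega(\sqrt d)}$\\\hline
Thm.~\ref{thm:bc} & every rule & $b,c$ & every & $n^{O(\sqrt d)}(1+W\sigma^{-2})$\\\hline
\end{tabular}
\caption{Bounds on the number of pivots. The classical rules are Dantzig's rule, steepest edge and greatest improvement. $W$ is the increase of the objective along the path. Our lower bounds have $n\le 3d$ and $\sigma=d^{-O(1)}$, and the last one has $W\le2$.}
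\label{table:compare}
\end{table}

\section{Preliminaries}
We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. For $n\ge d\ge2$ we consider the program
\[
\max\{c^\top x : x\in P\},\qquad P=\{x\in\R^d : a_i^\top x\le b_i,\ i\in[n]\},
\]
where $a_i^\top$ is the $i$th row of $A$. The \emph{slack} of constraint $i$ is $s_i(x)=b_i-a_i^\top x$. In the \emph{smoothed model}, $(a_i,b_i)=(\bar a_i,\bar b_i)+\sigma g_i$, where $\|(\bar a_i,\bar b_i)\|\le1$, $0<\sigma\le1$, and the $g_i$ are independent standard Gaussian vectors. The objective $c$ is fixed. Our results also hold if $c$ is a unit vector plus independent Gaussian noise of the same level.

If $b$ has a density given $A$, then almost surely $P$ is \emph{simple}: exactly $d$ constraints are tight at each vertex. Releasing one of them defines an edge. We normalize its direction $u$ so that the released slack grows at unit speed, and let $\theta$ be the largest feasible step along $u$. The edge is \emph{improving} if $c^\top u>0$. It has three \emph{scores}: its \emph{rate} $c^\top u$, its \emph{slope} $c^\top u/\|u\|$, and its \emph{gain} $\theta c^\top u$. Dantzig's rule maximizes the rate, the steepest edge rule the slope, and the greatest improvement rule the gain. We call these the \emph{classical rules}.

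\begin{algorithm}
\caption{Simplex method}\label{alg:simplex}
\begin{algorithmic}[1]
\STATE $v\gets$ any vertex of $P$
\WHILE{$v$ has an improving edge}
\STATE let the pivot rule select an improving edge, with direction $u$ and step $\theta$
\STATE if $\theta=\infty$, stop and report that the program is unbounded; otherwise $v\gets v+\theta u$
\ENDWHILE
\end{algorithmic}
\end{algorithm}

A path along edges of $P$ is \emph{monotone} if the objective strictly increases on it. We denote by $\ell(A,b,c)$ the largest number of edges of a monotone path. It bounds the number of pivots of Algorithm \ref{alg:simplex} for every rule and every start, and it is at most $n^d$.

We use two standard facts. If $X$ is a real Gaussian variable with any mean and standard deviation $s$, and $g$ is standard Gaussian in $\R^N$, then for $t>0$,
\begin{equation}\label{eq:gauss}
\Pr[|X|\le t]\le t/s,\qquad \Pr[\|g\|\ge\sqrt N+t]\le e^{-t^2/2}.
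\end{equation}

\subsection{Lower bound for the classical pivot rules}

\begin{theorem}\label{thm:lower}
There are absolute constants $C,c_0>0$ such that for infinitely many $d$ there is a program $(\bar A,\bar b,c)$ with $n\le3d$ and the following property. For every $0<\sigma\le d^{-C}$, with probability at least $0.9$, the perturbed program has a vertex from which each classical rule takes at least $2^{c_0d^{1/3}}$ pivots, however ties are broken.
\end{theorem}

The proof needs a hard program of small dimension and a lemma on cancelling noise. Throughout this subsection $k$ is a sufficiently large integer, $\omega=4^{-k}$, and $\kappa_i=(2k-i)/k^3$ for $i\in[k]$.

The \emph{core} $Q\subset\R^{2k}$ has variables $\alpha_i,\beta_i$ for $i\in[k]$ and objective $\alpha_k$. With $\alpha_0=0$, its constraints at \emph{level} $i$ are
\[
\pm\beta_i\le\omega,\qquad
\frac{\alpha_{i-1}-\alpha_i}{2\kappa_i}\pm\frac{\beta_i}{2}\le0,\qquad
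\frac{\alpha_{i-1}+\alpha_i-4^i\omega}{2\kappa_i}\pm\frac{\beta_i}{2}\le0 .
\]
By induction, $0\le\alpha_i\le4^i\omega\le1$ on $Q$. Given $\alpha_{i-1}$, these constraints define a hexagon in the $(\alpha_i,\beta_i)$-plane. Its three \emph{lower} vertices are the bottom $(\alpha_{i-1},0)$ and the points $(\alpha_{i-1}+\kappa_i\omega,\pm\omega)$. Its three \emph{upper} vertices are the top $(4^i\omega-\alpha_{i-1},0)$ and the points $(4^i\omega-\alpha_{i-1}-\kappa_i\omega,\pm\omega)$. It has four \emph{slanted} edges, which meet the bottom or the top, and two \emph{vertical} edges, of length $4^i\omega-2\alpha_{i-1}-2\kappa_i\omega\ge\omega$. A vertex of $Q$ is a choice of one hexagon vertex at each level. An edge of $Q$ changes the choice at one level along a hexagon edge.

\begin{lemma}\label{lem:core}
The polytope $Q$ is simple and has the following properties.
\begin{enumerate}
\item[(a)] Every nonzero slack at a vertex is at least $\omega$, and every edge has length at least $\omega$. The entries of every edge direction are at most $1$ in absolute value. On every edge, the absolute values of the rate, the slope, and the gain divided by $\omega$ are at least $1/(2k^2)$.
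\item[(b)] Among the improving edges at a vertex, each of the three scores prefers any vertical edge to any slanted edge, and a slanted edge to any slanted edge of a higher level. It does so by a factor of at least $1+1/(3k)$.
\item[(c)] Any rule with the preferences in (b) takes $3(2^k-1)$ pivots from the origin.
\end{enumerate}
\end{lemma}
\begin{proof}
Simplicity and the bounds on slacks and lengths can be read off the hexagon vertices. Along an edge of level $i$, lower levels do not move. At each level $j>i$, the coordinate $\beta_j$ is constant, and the change in $\alpha_j$ equals the change in $\alpha_{j-1}$ at a lower vertex and its negative at an upper vertex. Hence a change $\Delta$ in $\alpha_i$ changes the objective by $\pi_i\Delta$, where the \emph{orientation} $\pi_i$ is $-1$ to the number of levels above $i$ that are at an upper vertex.

Per unit of released slack, a slanted edge changes $\beta_i$ by $\pm1$ and $\alpha_i$ by $\pm\kappa_i$. A vertical edge changes $\alpha_i$ by $\pm2\kappa_i$ and leaves $\beta_i$ fixed. In absolute value, the scores are therefore
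\[
\begin{array}{l|ccc}
&\text{rate}&\text{slope}&\text{gain}\\\hline
\text{slanted}&\kappa_i&\kappa_i\big(1+(k-i+1)\kappa_i^2\big)^{-1/2}&\kappa_i\omega\\
\text{vertical}&2\kappa_i&(k-i+1)^{-1/2}&\ge\omega
\end{array}
\]
We have $k^{-2}\le\kappa_i<2k^{-2}$, and the ratios $\kappa_i/\kappa_{i+1}$ and $2\kappa_k/\kappa_1$ are at least $1+1/(2k)$. This proves (a) and (b).

For (c), call level $i$ \emph{worst} if it is at the bottom with $\pi_i=1$ or at the top with $\pi_i=-1$. Call it \emph{best} if it is at the opposite vertex. We claim that if levels $1,\dots,i$ are worst and no higher level has an improving vertical edge, then the next $3(2^i-1)$ pivots occur at levels $1,\dots,i$ and leave all of them best. This is vacuous for $i=0$. For $i\ge1$, level $i$ initially has no vertical edge, so by induction the levels below $i$ become best. The rule next takes a slanted edge of level $i$. Level $i$ now has the only improving vertical edge, which is taken. This reverses all lower orientations, so the lower levels are worst again, and the only improving edge of level $i$ is slanted. By induction the lower levels become best once more, and one slanted edge makes level $i$ best. The count is $2\cdot3(2^{i-1}-1)+3=3(2^i-1)$. At the origin all levels are worst, which proves (c).
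\end{proof}

Let $m=C_0k^2$, where $C_0$ is a large absolute constant. For $t,t'\in\{\pm1\}^m$ define the \emph{overlap} $\gamma(t,t')=(1+2t^\top t')/(2m+1)$.

\begin{lemma}\label{lem:cancel}
Let $q,r\le7k$ and $\mu=k^{-4}$. For each $t=(t_1,\dots,t_q)\in(\{\pm1\}^m)^q$, $l\in[q]$ and $i\in[r]$, fix a vector $y_{t,l}$ and a number $\tau_{t,l,i}\in[-\mu,\mu]$. Suppose that
\[
\big|y_{t,l}^\top y_{t',l'}-\mathbf 1_{l=l'}\,\gamma(t_l,t'_l)\big|\le\mu\qquad\text{for all }t,t',l,l'.
\]
If $g_1,\dots,g_r$ are independent standard Gaussian vectors, then with probability at least $0.95$ there is a $t$ such that $|g_i^\top y_{t,l}+\tau_{t,l,i}|\le\omega^2$ for all $i$ and $l$.
\end{lemma}
\begin{proof}
Let $E_t$ be the event that $t$ has this property, let $Z$ be the number of such $t$, and put $p=2\omega^2/\sqrt{2\pi}$. If $\Sigma$ and $\Sigma_0\succeq I/2$ are covariance matrices of order at most $2q$ that differ entrywise by at most $\mu$, then $\det\Sigma=(1+O(q^2\mu))\det\Sigma_0$. The $r$th power of this factor is $1+o(1)$. Integrating the Gaussian density over a cube of side $2\omega^2$, once for each $i$, gives $\Pr[E_t]=(1+o(1))p^{rq}$ uniformly in $t$.

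For a pair $t,t'$, write $\gamma_l=\gamma(t_l,t'_l)$ and $F=\{l:|\gamma_l|\le1/2\}$. Keep all conditions of $E_t$, and only the conditions of $E_{t'}$ with $l\in F$. For each $i$, the covariance matrix of the retained variables is within $\mu$ entrywise of a block diagonal matrix $\Sigma_0\succeq I/2$ with determinant $\prod_{l\in F}(1-\gamma_l^2)$. Bounding the density by its maximum gives
\[
\Pr[E_t\cap E_{t'}]\le(1+o(1))\,p^{r(q+|F|)}\prod_{l\in F}(1-\gamma_l^2)^{-r/2}.
\]
For uniformly random $t,t'$ the $\gamma_l$ are independent copies of one variable $\gamma$. Since $(1-\gamma^2)^{-1/2}\le e^{\gamma^2}$ for $|\gamma|\le1/2$, we obtain
\[
\frac{\E Z^2}{(\E Z)^2}\le(1+o(1))\Big(\E e^{r\gamma^2}+p^{-r}\Pr[|\gamma|>1/2]\Big)^q .
\]
Here $|\gamma|\le(1+|S|)/m$, where $S$ is a sum of $m$ independent signs. The standard bound $\E e^{\lambda S^2}\le(1-2\lambda m)^{-1/2}$, valid for $0\le\lambda<1/(2m)$, gives
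\[
\E e^{r\gamma^2}\le e^{2r/m^2}(1-4r/m)^{-1/2}=1+O(r/m).
\]
Hoeffding's inequality gives $\Pr[|\gamma|>1/2]\le\Pr[|S|>m/3]\le2e^{-m/18}$, while $p^{-r}\le e^{25k^2}$. For large $C_0$ the ratio is thus at most $(1+o(1))e^{O(rq/m)}=(1+o(1))e^{O(1/C_0)}$. The lemma follows from $\Pr[Z>0]\ge(\E Z)^2/\E Z^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\emph{The program.} Let $z=\mathbf 1+(\alpha,\beta)\in\R^{2k}$, and let $z_0$ denote the constant $1$. Add variables $w_{lj}$ for $0\le l\le2k$ and $j\in[2m]$. The objective is still $\alpha_k$. The constraints are the $6k$ core constraints, together with
\[
\text{the \emph{selectors} }\ \pm w_{lj}\le z_l\qquad\text{and two \emph{guards} }\ \pm\rho\sum_{l,j}w_{lj}\le\omega,
\]
where $0<\rho<1$ is fixed below. Then $d=2k+2m(2k+1)=\Theta(k^3)$ and $n\le3d$. All rows have norm at most $k^3$. Dividing them all by $k^3$ changes no decision of the three rules. So we may work with the rows as written, at the cost of a factor $k^3$ in $\sigma$.

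We write $O^*(x)$ for a quantity of norm at most $k^{O(1)}x$, where the exponent does not depend on $\rho$ or $\sigma$. By \eqref{eq:gauss}, with probability $1-o(1)$ all the noise, including any noise in $c$, is $O^*(\sigma)$. We first take $\rho=k^{-C_1}$ with $C_1$ large, and then any $\sigma\le k^{-C_2}$ with $C_2$ large compared with $C_1$.

\emph{Choosing a face.} Condition on the noise in the selectors, and assume that it is $O^*(\sigma)$. For $t=(t_0,\dots,t_{2k})$ with $t_l\in\{\pm1\}^m$, let $\hat t_l=(t_l,-t_l)\in\{\pm1\}^{2m}$, and \emph{select} the constraints $\hat t_{lj}w_{lj}\le z_l$. Making the selected constraints tight expresses $w$ as an affine function of $z$, which we write as $(1,z,w)=Y_t(1,z)$. Without noise we would get the matrix $\bar Y_t$ given by $w_{lj}=\hat t_{lj}z_l$. For all $t$ we have $Y_t-\bar Y_t=O^*(\sigma)$, and this difference vanishes in the first $2k+1$ rows. Let $y_{t,l}$ be column $l$ of $Y_t/\sqrt{2m+1}$. Then $y_{t,l}^\top y_{t',l'}=\mathbf 1_{l=l'}\gamma(t_l,t'_l)+O^*(\sigma)$.

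Write each of the $r=6k+2$ core and guard constraints as $(f_i+\sigma g_i)^\top(1,z,w)\le0$, where $f_i$ is its unperturbed coefficient vector. After the substitution, its coefficient vector with respect to $(1,z)$ is
\[
\bar Y_t^\top f_i+\sigma\big(Y_t^\top g_i+(Y_t-\bar Y_t)^\top f_i/\sigma\big).
\]
For a core row, $\bar Y_t^\top f_i$ is the corresponding constraint of $Q$, and $(Y_t-\bar Y_t)^\top f_i=0$. For a guard, $\bar Y_t^\top f_i$ is the constraint $0\le\omega$, because each $\hat t_l$ sums to zero, and $(Y_t-\bar Y_t)^\top f_i/\sigma=O^*(\rho)$. So Lemma \ref{lem:cancel} applies with $q=2k+1$. With probability at least $0.95$ it yields a $t$ for which all these coefficients are within $\sigma\sqrt{2m+1}\,\omega^2\le\omega^2$ of those of $\bar Y_t^\top f_i$. Fix such a $t$, and assume from now on that all the noise is $O^*(\sigma)$. Both events hold with probability at least $0.9$.

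\emph{The face is a copy of the core.} The columns of an inverse basis matrix of $Q$ are edge directions, up to sign. By Lemma \ref{lem:core}(a) these inverses have norm $k^{O(1)}$. Fix a vertex of $Q$, and make its tight constraints and the selected constraints tight in the perturbed program. The $z$-coordinates of the resulting point differ from those of the vertex by $O^*(\omega^2)$. Its core slacks differ from those in $Q$ by $O^*(\omega^2)=o(\omega)$, and its guard slacks are $\omega+O^*(\omega^2)$. Each unselected selector has slack $2z_l-O^*(\sigma)\ge1$. The point is therefore a vertex of $P$ with exactly $d$ tight constraints. Adjacent vertices of $Q$ give vertices of $P$ that share $d-1$ tight constraints, so they are adjacent.

\emph{Scores of core edges.} Consider an edge of $Q$ with displacement $e$, so that $\|e\|\ge\omega$. Its copy has displacement $e+O^*(\omega^2)$ in $z$. The length of the copy is $\sqrt{2m+1}\,\|e\|(1+O^*(\sigma+\omega))$, and its gain differs from that of $e$ by $O^*(\sigma+\omega)\|e\|$. The released slack at its far end changes by $O^*(\omega^2)$. By Lemma \ref{lem:core}(a), all three scores are preserved up to a relative error $O^*(\sigma+\omega)=o(1/k)$, apart from a common factor $(2m+1)^{-1/2}$ in the slopes. So the same core edges are improving, and the preferences in Lemma \ref{lem:core}(b) persist. The rate, the slope, and the gain divided by $\omega$ of an improving core edge are at least $k^{-O(1)}$.

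\emph{Scores of the other edges.} Any other edge at one of these vertices releases a selected constraint $(l,j)$. The unperturbed basis matrix is block triangular, with an inverse of norm $k^{O(1)}$. Without noise, the direction would be plus or minus the coordinate vector of $w_{lj}$. The actual direction differs from this by $O^*(\sigma)$. Hence its rate and slope are $O^*(\sigma)$. Moreover, one of the two guards loses slack at speed $\rho-O^*(\sigma)\ge\rho/2$. Thus $\theta\le4\omega/\rho$, and the gain is $O^*(\sigma/\rho)\,\omega$. For large $C_2$, all three scores are smaller than those of any improving core edge.

Starting from the copy of the origin, each classical rule therefore stays on the face and obeys Lemma \ref{lem:core}(b) for as long as a core edge is improving. By Lemma \ref{lem:core}(c) it takes at least $3(2^k-1)=2^{\Omega(d^{1/3})}$ pivots.
\end{proof}

\subsection{Relaxed strict complementarity condition}
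For the rest of the paper let $K=\lceil\sqrt d\rceil$. The following condition concerns a set $\mW$ of vertices of $P$.

\begin{assumption}[strict complementarity with $K$ exceptions]\label{ass:strict}
There is a margin $\delta>0$ such that at every $v\in\mW$, at most $d+K$ constraints have slack at most $\delta$.
\end{assumption}

To see the connection with \cite{G}, take $b=\mathbf 1$ and view $v$ as a linear objective on the convex hull of the $a_i$. Its optimal face is spanned by the $d$ tight constraints. The condition of \cite{G} asks that all other extreme points trail this face by a margin, whereas we exempt $K$ of them. With these exceptions, perturbation supplies a subexponential margin at all vertices simultaneously.

\begin{theorem}[perturbation implies a margin]\label{thm:margin}
Let $\delta=\sigma n^{-3K}$. In the smoothed model, with probability at least $1-n^{-d}$, every vertex $v$ has at most $d+K$ constraints with slack at most $\delta\max\{1,\|v\|\}$. If $A$ is fixed and only $b$ is perturbed, the same holds with the threshold $\delta$.
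\end{theorem}
\begin{proof}
Suppose that a set $S$ of $d+K+1$ constraints violates the first claim at $v$, and let $M_S$ consist of the corresponding rows of $[A\ b]$. The largest coordinate of $(v,-1)$ in absolute value, say the $j$th, is at least $\max\{1,\|v\|\}/\sqrt d$. Dividing $M_S(v,-1)$ by it shows that column $j$ of $M_S$ is within distance $\delta\sqrt{d|S|}\le\delta n$ of the span of the other $d$ columns.

Fix $S$ and $j$, and condition on the other columns. Their span has codimension at least $K+1$. Applying \eqref{eq:gauss} in $K+1$ orthonormal directions perpendicular to it bounds the probability of this event by $(\delta n/\sigma)^{K+1}$. There are at most $n^{d+K+2}$ pairs $(S,j)$. Since $K\ge2$ and $K^2\ge d$, the total probability is at most $n^{d-3K^2-K+3}\le n^{-d}$. For the second claim, apply the same argument directly to the column $b$.
\end{proof}

\section{Main Results}

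\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that in the smoothed model, for every $\bar A$, $\bar b$ and $c$,
\[
\Pr\big[\ell(A,b,c)>n^{C\sqrt d}\sigma^{-2}\big]=O(n^{-d})\qquad\text{and}\qquad
\E\,\ell(A,b,c)\le n^{C\sqrt d}\sigma^{-2}.
\]
\end{theorem}

The theorem bounds all monotone paths at once. It therefore covers deterministic, randomized and history-dependent rules, and starting vertices that depend on the noise. It does not require $P$ or the objective to be bounded. An independently perturbed $c$ is covered by conditioning on it.

The proof uses two lemmas. The first shows that under a margin, the number of vertices near an affine subspace is governed by the dimension of that subspace. The second is the main step. It plays the role that confinement near the optimal face plays in \cite{G}, but it holds at every level of the objective. In both lemmas $A$ and $b$ are fixed, $P$ is simple, $\|a_i\|\le\Lambda$ for all $i$, and $\mW$ satisfies Assumption \ref{ass:strict} with margin $\delta$. We put $R=\delta/(2\Lambda)$.

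\begin{lemma}\label{lem:count}
At most $n^{3K}$ vertices of $\mW$ lie within distance $R$ of any affine subspace $L$ of dimension at most $K$.
\end{lemma}
\begin{proof}
For $x\in L$ let $S(x)=\{i:s_i(x)\le\delta/2\}$. An arrangement of $n$ hyperplanes in dimension at most $K$ has at most $\sum_{j\le K}\binom nj\le(n+1)^K$ regions. The number of distinct sets $S(x)$ obeys the same bound. Indeed, choose one point for each set, and raise the threshold $\delta/2$ slightly so that no set changes and no chosen point lies on a hyperplane.

Let $v\in\mW$ be within distance $R$ of $x\in L$. Every slack differs by at most $\delta/2$ between $v$ and $x$. Hence $S(x)$ contains the $d$ constraints that are tight at $v$, and each constraint in $S(x)$ has slack at most $\delta$ at $v$. Assumption \ref{ass:strict} gives $|S(x)|\le d+K$. So $v$ is determined by the set $S(x)$ and one of its at most $n^K$ subsets of size $d$. The total is at most $(n+1)^Kn^K\le n^{3K}$.
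\end{proof}

\begin{lemma}\label{lem:flat}
Let $c$ be Gaussian with any mean and covariance $\sigma_c^2I$, and let $\epsilon=\sigma_cRn^{-7K}$. With probability at least $1-n^{-2d}$ the following holds. Every path in $\mW$ whose objective values lie in an interval of length $\epsilon$ stays within distance $R$ of an affine subspace of dimension less than $K$, and hence has at most $n^{3K}$ vertices.
\end{lemma}
\begin{proof}
Given $v_0,\dots,v_K\in\mW$, let $L_j$ be the affine hull of $v_0,\dots,v_j$. Call the sequence \emph{escaping} if for each $j\in[K]$,
\begin{enumerate}
\item[(i)] $\dist(v_j,L_{j-1})>R$, and
\item[(ii)] $v_j$ is adjacent to a vertex of $\mW$ that is within distance $R$ of $L_{j-1}$.
\end{enumerate}
This notion does not involve $c$. There are at most $n^d$ choices for $v_0$. Given $v_0,\dots,v_{j-1}$, Lemma \ref{lem:count} and (ii) leave at most $dn^{3K}$ choices for $v_j$. So there are at most $n^{d+K+3K^2}\le n^{5K^2}$ escaping sequences.

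Fix one of them. Conditioned on the values $c^\top(v_i-v_0)$ for $i<j$, the variable $c^\top(v_j-v_0)$ is Gaussian with standard deviation $\sigma_c\dist(v_j,L_{j-1})>\sigma_cR$. By \eqref{eq:gauss},
\[
\Pr\big[\,|c^\top(v_j-v_0)|\le\epsilon\ \text{ for all }j\in[K]\,\big]\le\Big(\frac{\epsilon}{\sigma_cR}\Big)^K=n^{-7K^2}.
\]
Thus, with probability at least $1-n^{-2K^2}\ge1-n^{-2d}$, no escaping sequence has all its objective values in an interval of length $\epsilon$.

Assume this event, and consider a path as in the statement. Let $v_0$ be its first vertex. Having chosen $v_0,\dots,v_{j-1}$, let $v_j$ be the first vertex of the path at distance greater than $R$ from $L_{j-1}$, if there is one. It is not $v_0$, and its predecessor on the path witnesses (ii). The construction cannot reach $v_K$, so the whole path is within distance $R$ of some $L_j$ with $j<K$. Lemma \ref{lem:count} bounds the number of its vertices.
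\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\|c\|=1$. We may also assume that $\sigma\ge n^{-d}$, since otherwise the trivial bound $\ell\le n^d$ suffices. Let $\xi$ be an independent Gaussian vector with mean zero and covariance $\sigma_c^2I$, where $\sigma_c=\sigma/(90n^3)$. We first bound $\ell(A,b,c+\xi)$ and then remove $\xi$.

By \eqref{eq:gauss}, each of the events
\begin{equation}\label{eq:norms}
\big\|[A\ b]-[\bar A\ \bar b]\big\|_F\le4n\sigma,\qquad \|\xi\|\le\frac{\sigma}{30n^2}
\end{equation}
fails with probability at most $e^{-2n^2}\le n^{-d}$. The first implies $\|[A\ b]\|_F\le5n$, and the second implies $\|c+\xi\|\le2$.

Next consider the $d\times d$ submatrices $A_I$ of $A$. By \eqref{eq:gauss} and a union bound, with probability at least $1-n^{-d}$, every row of every $A_I$ is at distance at least $\sigma n^{-2d-1}$ from the span of the other rows. Then $\|A_I^{-1}\|\le\sqrt d\,n^{2d+1}/\sigma$ for all $I$. Together with \eqref{eq:norms}, this shows that every vertex has norm at most $2^J$, for an integer $J=O(d\log n)$.

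Fix $(A,b)$ for which these bounds and Theorem \ref{thm:margin} hold and $P$ is simple. For $0\le j\le J$ let $\mW_j$ be the set of vertices with $\max\{1,\|v\|\}\ge2^j$. It satisfies Assumption \ref{ass:strict} with margin $2^j\sigma n^{-3K}$, and it does not depend on $\xi$. Apply Lemma \ref{lem:flat} to each $\mW_j$ with $\Lambda=5n$ and objective $c+\xi$. Except with probability $(J+1)n^{-2d}=O(n^{-d})$, every path in $\mW_j$ whose objective values lie in an interval of length $2^j\epsilon$ has at most $n^{3K}$ vertices, where
\[
\epsilon=\frac{\sigma_c\,\sigma\,n^{-10K}}{10n}=\frac{\sigma^2}{900\,n^{10K+4}}.
\]

Divide the objective values into the classes
\[
I_0=[-4,4],\qquad I_j=\{y:2^{j+1}<|y|\le2^{j+2}\}\quad(1\le j\le J).
\]
Since $\|c+\xi\|\le2$, the value of every vertex lies in some $I_j$, and a vertex with value in $I_j$ belongs to $\mW_j$. Partition each $I_j$ into at most $9/\epsilon$ intervals of length at most $2^j\epsilon$. The vertices of a monotone path with values in one such interval are consecutive. They form a path in $\mW_j$, so there are at most $n^{3K}$ of them. Consequently
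\begin{equation}\label{eq:randomc}
\Pr[\ell(A,b,c+\xi)>N]=O(n^{-d}),\qquad N=\frac{9(J+1)n^{3K}}{\epsilon}=n^{O(\sqrt d)}\sigma^{-2}.
\end{equation}

It remains to remove $\xi$. Fix $b$, and fix $\xi$ satisfying \eqref{eq:norms}. The matrix $T=I+c\xi^\top$ is invertible and $T^\top c=c+\xi$. The substitution $x=Tx'$ therefore gives
\[
\ell(A,b,c)=\ell(AT,b,c+\xi).
\]
Let $\varphi$ be the density of $A$. If $\|A-\bar A\|_F\le4n\sigma$, then $\|AT-A\|_F=\|Ac\|\|\xi\|\le\sigma/(6n)$. It follows that $\|AT-\bar A\|_F^2\le\|A-\bar A\|_F^2+2\sigma^2$, and hence $\varphi(A)\le e\,\varphi(AT)$. The map $A\mapsto AT$ has Jacobian determinant $(1+c^\top\xi)^n\ge1/2$. Changing variables, for every measurable set $\mathcal E$ of matrices,
\[
\Pr\big[AT\in\mathcal E,\ \|A-\bar A\|_F\le4n\sigma\big]\le2e\,\Pr[A\in\mathcal E].
\]
Take $\mathcal E=\{B:\ell(B,b,c+\xi)>N\}$ and average over $b$ and $\xi$. By \eqref{eq:randomc},
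\[
\Pr[\ell(A,b,c)>N]\le2n^{-d}+2e\,\Pr[\ell(A,b,c+\xi)>N]=O(n^{-d}).
\]
Since $\ell\le n^d$ always, we also get $\E\,\ell(A,b,c)\le N+O(1)$.
\end{proof}

The two lemmas used no randomness in $A$. If $A$ is left unperturbed, the exponent $\sqrt d$ is the right one, up to a factor $\log n$.

\begin{theorem}\label{thm:bc}
Suppose that $A$ is fixed with $\|a_i\|\le1$, and that only $b$ and $c$ receive independent Gaussian noise of level $\sigma$. There are absolute constants $C,c_0>0$ for which the following hold.
\begin{enumerate}
\item[(a)] With probability at least $1-2n^{-d}$, every monotone path has at most $n^{C\sqrt d}(1+W\sigma^{-2})$ edges, where $W$ is the increase of the objective along it.
\item[(b)] For infinitely many $d$ there is a program with $n\le3d$ such that, for $\sigma=d^{-C}$ and with probability at least $0.9$, there is a vertex from which each classical rule takes $2^{c_0\sqrt d}$ pivots before the objective has increased by $2$.
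\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:margin}, the set of all vertices satisfies Assumption \ref{ass:strict} with margin $\sigma n^{-3K}$, except with probability $n^{-d}$. Apply Lemma \ref{lem:flat} with $\Lambda=1$ and $\sigma_c=\sigma$, so that $\epsilon=\sigma^2n^{-10K}/2$. A monotone path splits into at most $1+W/\epsilon$ pieces with at most $n^{3K}$ vertices each. This proves (a).

For (b), use the program from the proof of Theorem \ref{thm:lower}, keeping only the variables $w_{0j}$. Now $d=2k+2m=\Theta(k^2)$ and $n\le3d$. Besides the noise in $b$ and $c$, add auxiliary Gaussian noise of level $\sigma$ to the $w$-coefficients of the core and guard rows. When the selected constraints are tight, $w$ is a constant vector $w_t=\hat t_0+O^*(\sigma)$. So only the constant coefficients of the core and guard rows are disturbed. Lemma \ref{lem:cancel} cancels this disturbance, with $q=1$ and $y_t=(1,w_t)/\sqrt{2m+1}$.

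The rest of that proof applies without change, except that core edges are no longer lengthened by the factor $\sqrt{2m+1}$. With probability at least $0.9$, all the noise is $O^*(\sigma)$ and each classical rule takes $3(2^k-1)$ pivots on the face, during which the objective increases by $1+o(1)$ at most. By averaging, some fixed value of the auxiliary noise, of norm $O^*(\sigma)$, retains this probability. Include that value in $A$, and divide all rows by $k^3$ as before.
\end{proof}

\section{Discussion}
Gaussian noise affects the simplex method in a way that does not depend on the pivot rule. It creates a strict complementarity margin with about $\sqrt d$ exceptions (Theorem \ref{thm:margin}), and this makes every monotone path subexponential when $n$ and $1/\sigma$ are polynomial in $d$ (Theorem \ref{thm:main}). The noise does not remove hard instances altogether, because a hard program of dimension about $d^{1/3}$ can survive on one of exponentially many faces (Theorem \ref{thm:lower}).

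Two questions remain open. The first is the correct power of $d$ in the exponent when $A$ is perturbed. It lies between $1/3$ and $1/2$, and it equals $1/2$ when $A$ is fixed (Theorem \ref{thm:bc}). The second is whether a classical rule has polynomial smoothed complexity from a starting basis that is prescribed before the noise is drawn. Theorem \ref{thm:lower} shows that a proof of such a bound would have to use how the start is chosen.

\end{document}
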